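\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\title[Flexible Graph Connectivity and Capacitated Network Design]{Constant-Factor Approximation Algorithms for Flexible Graph Connectivity and Capacitated Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\del}{\delta}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\cross}{\operatorname{cr}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\fgc}{\mathrm{FGC}}
\newcommand{\pqfgc}{(p,q)\text{-}\fgc}
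\newcommand{\capk}{\mathrm{Cap}\text{-}k\text{-}\mathrm{ECSS}}

\begin{document}

\begin{abstract}
We give the first constant-factor approximation algorithms for two network design problems. In the $(p,q)$-Flexible Graph Connectivity problem, $\pqfgc$, every edge of a graph is either safe or unsafe, and we seek a cheapest spanning subgraph that stays $p$-edge connected when any $q$ or fewer unsafe edges fail. In the Capacitated $k$-Connected Subgraph problem, $\capk$, the edges have capacities, and we seek a cheapest spanning subgraph in which every cut has capacity at least $k$. On $n$-vertex graphs, the best general guarantees were $O(\log n)$ and $O(\log\min(n,k))$, respectively. Our algorithms are deterministic, and their approximation factors are absolute constants. They also show that the knapsack-cover relaxations of both problems have constant integrality gap.

Both algorithms use a new rounding theorem. Take any family of $\beta$-approximate minimum cuts of a capacitated graph, and any fractional edge-set $y$ on the same vertices. At $(2\beta)^{O(1)}$ times the cost of $y$, one can buy an edge-set that has at least $\lfloor y(\del(S))\rfloor$ edges in every cut $\del(S)$ of the family.
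\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

When all edges are equally reliable and have equal capacity, a cheapest $k$-edge connected spanning subgraph can be approximated within a factor of two \cite{KV94}. This paper concerns two standard models in which the edges are not alike. In both models the existence of a constant-factor approximation has been open.

Throughout, $G=(V,E)$ is an undirected loopless multigraph on $n\ge2$ vertices with nonnegative rational costs $c$ on the edges. A solution is a subset of $E$, so no edge can be bought twice. For a nonempty set $S\subsetneq V$, let $\del(S)$ be the set of edges with exactly one end-vertex in $S$, and let $\del_F(S)=\del(S)\cap F$. We refer to both $S$ and $\del(S)$ as a \emph{cut}. For a vector $x$ indexed by edges, we write $x(F)=\sum_{e\in F}x_e$ and $c(x)=\sum_e c_ex_e$.

The model of \emph{Flexible Graph Connectivity} is due to Adjiashvili, Hommelsheim and M\"uhlenthaler \cite{AHM22}. Its general form, $\pqfgc$, was studied by Boyd, Cheriyan, Haddadan and Ibrahimpur \cite{BCHI24}. Each edge is labeled safe or unsafe, and integers $p\ge1$ and $q\ge0$ are given. An edge-set $F$ is feasible if $(V,F)$ is $p$-edge connected after the removal of any $q$ or fewer unsafe edges. Equivalently, every cut $\del_F(S)$ must have at least $p$ safe edges or at least $p+q$ edges in total. We seek a feasible set of minimum cost.

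Boyd et al.\ gave an $O(q\log n)$-approximation algorithm for $\pqfgc$, and Ibrahimpur and V\'egh \cite{IV25} gave a randomized $O(\log n)$-approximation algorithm. Constant factors are known for $q=1$ \cite{BCHI24}, for $q=2$ \cite{BCGI24}, for $q=3$ \cite{Bansal25}, and for $p=1$ \cite{BCKS25}; see \cite{CJ23} for further special cases. Chandrasekaran and Kalathur \cite{CK26} report a recent factor of $(p+q)^{O(pq)}$. They pose the problem of a constant independent of $p$ and $q$, and they conjecture that a disjunctive LP relaxation has constant integrality gap.

In the \emph{Capacitated $k$-Connected Subgraph} problem, $\capk$, each edge has an integer capacity $u_e$, and $F$ is feasible if $u(\del_F(S))\ge k$ for every cut $S$. We may assume that $1\le u_e\le k$. The known approximation factors include $\min(2k,|E|)$ by Goemans et al.\ \cite{GGPSTW94}, $O(\log n)$ by Chakrabarty, Chekuri, Khanna and Korula \cite{CCKK15}, $\min(k,2u_{\max})$ by Boyd et al.\ \cite{BCHI24}, and $O(\log(k/u_{\min}))$ by Bansal, Cheriyan, Khanna and Simmons \cite{BCKS25}. Here $u_{\max}$ and $u_{\min}$ are the largest and smallest capacities. The two logarithmic bounds use the knapsack-cover inequalities of Carr, Fleischer, Leung and Phillips \cite{CFLP00}.

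\subsection*{Our contributions:}
All of our algorithms are deterministic and run in polynomial time. The numbers $p,q,k$ and the capacities are part of the input, and $O(1)$ denotes an absolute constant.

\begin{theorem}\label{thm:fgc}
There is an $O(1)$-approximation algorithm for $\pqfgc$. Moreover, the relaxation \eqref{eq:fgclp} of this problem has integrality gap $O(1)$.
\end{theorem}

The relaxation \eqref{eq:fgclp} is the weakening of the LP of \cite{IV25} that appears in \cite{CJK26}. The LP of \cite{CK26} is at least as strong as that of \cite{IV25}, so the conjecture of Chandrasekaran and Kalathur follows. Our proof also applies to the multi-tier version of the problem with any fixed number $\ell\ge2$ of tiers. There it gives a factor of $\ell^{O(1)}$, in place of the factor $O(\ell^2\log n)$ of \cite{CJK26}.

\begin{theorem}\label{thm:cap}
There is an $O(1)$-approximation algorithm for $\capk$. Moreover, the knapsack-cover relaxation \eqref{eq:kc} of this problem has integrality gap $O(1)$.
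\end{theorem}

Both problems are APX-hard (see \cite{BCHI24}), so these factors are best possible up to the value of the constants, unless P$=$NP. Our constants are very large and we have not tried to optimize them. In particular, we do not improve the small constants known for the special cases above.

The two theorems rest on a rounding result. A cut of a capacitated graph is a \emph{$\beta$-approximate minimum cut} if its capacity is at most $\beta$ times the minimum. Call a family $\C$ of cuts \emph{$\beta$-near-minimum} if there is a capacitated graph on $V$, with positive minimum cut capacity, in which every member of $\C$ is a $\beta$-approximate minimum cut. This graph may be unrelated to $G$, and $\C$ need not have any uncrossing property.

\begin{theorem}\label{thm:round}
For every $\beta\ge1$ there is a number $\alpha(\beta)\le(2\beta)^{O(1)}$ with the following property. Given $y\in[0,1]^E$ and an explicitly listed $\beta$-near-minimum family $\C$, we can find in polynomial time a set $F\subseteq E$ such that $c(F)\le\alpha(\beta)\,c(y)$ and
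\[
|\del_F(S)|\ge\lfloor y(\del(S))\rfloor\qquad\text{for all }S\in\C.
\]
\end{theorem}

The algorithm of Theorem~\ref{thm:round} solves a covering LP, samples edges with probabilities proportional to their LP values, and repeats. We show that each round lowers the LP value by a constant factor. For the analysis, we place the vertices on a line so that a typical cut of $\C$ is a union of few intervals. We then construct a digraph of bounded out-degree, whose nodes are edges of $G$, such that every cut of this kind with a moderate number of edges spans an arc. The digraph lets us charge the failure of a cut to a few local events at its edges. This replaces the union bound that causes the factor $\log n$ in \cite{CCKK15,IV25}.

Theorem~\ref{thm:cap} needs a second idea. After we round each capacity class by Theorem~\ref{thm:round}, every remaining cut asks for one edge whose capacity is at least the deficiency of that cut. The deficiencies range over $\log k$ scales, and an edge of large capacity is useful at all of them. We use the inequalities satisfied by crossing cuts to build a single sparse digraph that serves all scales.

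Several ingredients come from earlier work. Charging failures to single elements through a sparsity bound is the idea of quasi-uniform sampling, due to Varadarajan \cite{Var10} and developed in \cite{CGKS12,BP12}. We pass from cuts of constant size to fractional cuts by a random subset, as Clarkson and Shor do \cite{CS89}. Re-solving an LP between rounds of sampling follows Byrka et al.\ \cite{BGRS13}. Our vertex order comes from Wolsey's analysis of Christofides' algorithm \cite{Wol80}, and it plays the role of Karger's tree packing \cite{Karger00}. The division of a capacitated covering problem into multi-cover problems and a ``priority'' covering problem is due to Chakrabarty, Grant and K\"onemann \cite{CGK10}.

Section~\ref{sec:round} proves Theorem~\ref{thm:round}. Section~\ref{sec:fgc} derives Theorem~\ref{thm:fgc} and its multi-tier extension. Section~\ref{sec:cap} treats the priority covering problem and proves Theorem~\ref{thm:cap}.

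\section{A Rounding Algorithm for Near-Minimum Cuts}\label{sec:round}

In this section we prove Theorem~\ref{thm:round}. We start with two known results. For a cyclic order $\pi$ of $V$ and a cut $S$, let $\cross_\pi(S)$ be the number of vertices whose successor in $\pi$ lies on the other side of the cut. This number is even and at least two.

\begin{proposition}[cf.\ \cite{Wol80}]\label{pro:order}
For every $\beta$-near-minimum family $\C$, there is a random cyclic order $\pi$ of $V$ such that $\Ex[\cross_\pi(S)]\le3\beta$ for all $S\in\C$.
\end{proposition}
\begin{proof}
Take the capacitated graph that certifies $\C$, and scale its capacities to a vector $x$ with minimum cut value $2$. Then $x$ dominates a convex combination of spanning trees, and for every vertex-set $W$ of even size, $x/2$ dominates a convex combination of $W$-joins \cite[Chapters~29 and~50]{Schrijver}. Draw a tree from the first combination, and then a join on its odd-degree vertices from the second. Their disjoint union is connected and Eulerian. Its expected number of edges in a cut $S\in\C$ is at most $\frac32x(\del(S))\le3\beta$. Shortcut an Euler tour to obtain $\pi$. Shortcutting does not increase the number of crossings of any cut.
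\end{proof}

\begin{proposition}[Mader; see \cite{Diestel}, Section~1.4]\label{pro:mader}
For every positive integer $j$, a simple graph of average degree at least $4j$ has a $j$-vertex connected subgraph.
\end{proposition}

\begin{definition}[Layout]
A \emph{layout} of $G$ for a cyclic order $\pi$ is obtained as follows. Cut $\pi$ open, and represent the vertices, in this order, by disjoint subintervals of a line segment. Give each edge two \emph{ends}, one in the subinterval of each of its end-vertices, so that all ends are distinct points.

A layout comes with three linear orders of $E$: by left end, by right end, and by nonincreasing capacity. In the third order ties are broken in a fixed way, and the order is arbitrary if there are no capacities. A subset of $E$ is \emph{$M$-simple} if it is a Boolean combination of at most $M$ initial segments of these orders.
\end{definition}

A \emph{$t$-coloring} partitions the line segment into at most $t$ intervals, with no boundary at an end of an edge, and colors each interval black or white. It \emph{cuts} the edges whose ends have different colors. If $\cross_\pi(S)<t$, then $\del(S)$ is the set of edges cut by a $t$-coloring, and hence it is $2t$-simple.

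For the next two lemmas, fix a layout and positive integers $t$ and $r$, and put
\[
s=t+r,\qquad L=160s^2.
\]
Consider an edge-set $Q$ and a $t$-coloring. An interval of the coloring is \emph{short} for $Q$ if it contains at most $L$ ends of edges of $Q$. An end of an edge of $Q$ is \emph{marginal} for $Q$ if it is among the first $L$ or the last $L$ such ends in its interval.

\begin{lemma}\label{lem:peel}
Every nonempty set $Q\subseteq E$ contains an edge $e$ with the following property. If a $t$-coloring cuts $e$ and cuts at most $r$ edges of $Q$, then an end of $e$ lies in an interval that is short for $Q$, or both ends of $e$ are marginal for $Q$.
\end{lemma}
\begin{proof}
If $2|Q|\le L$, then every interval is short. Otherwise, divide the $2|Q|$ ends into $\lceil2|Q|/L\rceil\le4|Q|/L$ \emph{blocks}, each of at most $L$ consecutive ends.

Suppose that an edge $e$ violates the property for some coloring. Name its ends $v$ and $v'$ so that $v'$ is not marginal. Let $I,I'$ be the intervals and $B,B'$ the blocks that contain $v,v'$. The colors of $I$ and $I'$ differ. As $v'$ is not marginal, we have $B'\subseteq I'$, and so $B\ne B'$. As $I$ is not short, it contains an end outside $B$. Thus
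\begin{equation}\label{eq:violate}
B'\subseteq I',\quad\text{and $I$ contains all ends of $B$ on one of the two sides of $v$.}
\end{equation}
We choose $e$ so that this is impossible. An edge with both ends in one block will do, so assume that $Q$ has no such edge.

Suppose that some two blocks are joined by more than $4s$ edges of $Q$. Among these edges, choose $e$ so that it is not one of the first $s$ or the last $s$ in either block. Then \eqref{eq:violate} implies that at least $s>r$ of these edges are cut, a contradiction.

In the remaining case, keep one edge of $Q$ for each adjacent pair of blocks. This gives a simple graph on the blocks with at least $|Q|/(4s)$ edges, so its average degree is at least $L/(8s)=20s$. By Proposition~\ref{pro:mader} it has a $5s$-vertex connected subgraph $N$. Since $|E(N)|>2s|V(N)|$, some edge $e$ of $N$ is not among the first $s$ or the last $s$ edges of $N$ in either of its blocks.

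Suppose that this edge violates the property. Delete from $N$ the block $B$, the at most $t-1$ blocks that contain ends of both colors, and the at most $r$ cut edges. These are at most $s$ deletions, so the remaining graph is connected. It contains $B'$, so all of its blocks have the color of $I'$. By \eqref{eq:violate}, at least $s$ edges of $N$ have an end in $B\cap I$. They lead to distinct blocks, of which at least $s-(t-1)=r+1$ remain. These $r+1$ edges are all cut, a contradiction.
\end{proof}

The digraphs below have edges of $G$ as their nodes, and they have no loops. A set \emph{spans} an arc if it contains both nodes of that arc.

\begin{lemma}\label{lem:digraph}
For every $P\subseteq E$ there is a digraph $\Gamma_P$ on $P$, of out-degree at most $4L+4L^2$, with the following property. If a $t$-coloring cuts at least $5t^2$ and at most $r$ edges of $P$, then these edges span an arc of $\Gamma_P$.
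\end{lemma}
\begin{proof}
By repeatedly removing an edge given by Lemma~\ref{lem:peel}, order $P$ as $e_1,e_2,\dots$ so that $e_i$ has the property of that lemma for $P_i=\{e_1,\dots,e_i\}$. We define two kinds of arcs leaving $e_i$.

First, add an arc to every earlier edge that has an end within $L$ positions of an end of $e_i$, in the sorted list of the ends of $P_i$. This gives at most $4L$ arcs.

Second, let $Z$ and $Z'$ be half-lines, each directed to the left or to the right. Call an edge $e_j$ \emph{$(Z,Z')$-close} if its left end is among the first $L$ ends of $P_j$ along $Z$, and its right end is among the first $L$ ends of $P_j$ along $Z'$. For every pair $(Z,Z')$ for which $e_i$ is close, add an arc from $e_i$ to the $(Z,Z')$-close edge $e_j$ with the largest index $j<i$, if there is one. This arc depends only on the directions of $Z,Z'$ and on which ends of $P_i$ they contain. Since $e_i$ is close, there are at most $2L$ possibilities for each half-line. This gives at most $4L^2$ arcs.

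Now take a coloring as in the statement. There are intervals $I,I'$ and six cut edges of $P$ with left end in $I$ and right end in $I'$. Let $e_i$ be any of the six other than the earliest. If $I$ or $I'$ is short for $P_i$, then there is an arc of the first kind from $e_i$ to the earliest of the six, and we are done. So assume that for each of these five edges $e_i$ neither interval is short for $P_i$. Then both ends of $e_i$ are marginal for $P_i$.

It follows that $e_i$ is $(Z,Z')$-close for some pair in which $Z$ starts at an endpoint of $I$ and runs through $I$, and $Z'$ does the same for $I'$. There are four such pairs, so two of the five edges, say $e_h$ and $e_i$ with $h<i$, are close for the same pair. For this pair, $e_i$ has an arc to a close edge $e_j$ with $h\le j<i$. Each of $I,I'$ contains more than $L$ ends of $P_h\subseteq P_j$. Hence the ends of $e_j$ lie in $I$ and $I'$, and $e_j$ is cut.
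\end{proof}

We next show how such digraphs control the failures of a random sample. We use the standard pairwise independent sample space, so that an algorithm can try every outcome.

\begin{definition}[$C$-sample]
Let $y\in[0,1/C]^E$. Choose a prime $N$ with $|E|\le N\le2|E|$, and label the edges by distinct residues $i_e$ modulo $N$. For independent uniform residues $g$ and $h$, the \emph{$C$-sample} of $y$ is
\[
X=\{e\in E:\ (g\,i_e+h)\bmod N<\lfloor NCy_e\rfloor\}.
\]
\end{definition}

The sample has $O(|E|^2)$ outcomes, and the events $e\in X$ are pairwise independent. We have $\Ex[c(X)]\le C\,c(y)$, and $\Ex|X\cap B|\ge C\,y(B)-1$ for every $B\subseteq E$.

\begin{lemma}\label{lem:repair}
For every integer $M\ge2$ there is an integer $K$, with $M\le K\le M^{O(1)}$, for which the following holds. Fix a layout, numbers $C\ge K$ and $\kappa\ge1$, and a vector $y\in[0,1/C]^E$. Let $\Rc$ be a family of $M$-simple sets $R$ with $y(R)\le4\kappa$. Let $P$ be a random set that contains each edge $e$ independently with some probability $\rho_e\le My_e/\kappa$. Suppose that each outcome $P$ carries a digraph $\Gamma_P$ of out-degree at most $M$, and that each $R\in\Rc$ spans an arc of $\Gamma_P$ with probability at least $1/M$.

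Then we can assign a vector $z$ to each outcome $X$ of the $C$-sample of $y$ so that
\begin{enumerate}[(i)]
\item $0\le z\le Ky$ and $\Ex[z]\le Ky/(C\kappa)$;
\item $z(R)\ge2\kappa$ for every $R\in\Rc$ with $|R\cap X|<2\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\varepsilon=1/(16M^3)$, $b=2M/\varepsilon+1$, $\gamma=\varepsilon/(Mb^3)$, and $K=32M^3b^3/\gamma$. For each edge $e$, define weights on $E$ by
\[
\mu_e(f)=\Pr[(e,f)\text{ is an arc of }\Gamma_P\mid e\in P],
\]
with $\mu_e=0$ if $\rho_e=0$. Then $\mu_e(E)\le M$ and $\mu_e(f)\le\rho_f\le My_f/\kappa$.

Scan each of the three orders of $E$ and divide it into consecutive groups, starting a new group whenever the $\mu_e$-weight of the current one would exceed $\varepsilon$. Each group is a singleton or has weight at most $\varepsilon$. Two consecutive groups together weigh more than $\varepsilon$, so each order has at most $b$ groups. A \emph{cell} of $e$ is an intersection of three groups, one from each order. A cell $B$ is \emph{heavy} if $\mu_e(B)\ge\varepsilon/b^3$, and in that case $y(B)\ge\gamma\kappa$.

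Say that $e$ \emph{fails} if one of its heavy cells contains fewer than $2\kappa$ edges of $X$. Put $z_e=4M^3y_e$ if $e$ fails, and $z_e=0$ otherwise. For a heavy cell $B$, the mean $\nu$ of $|X\cap B|$ satisfies $\nu\ge C\gamma\kappa-1\ge C\gamma\kappa/2\ge4\kappa$, and the variance is at most $\nu$. By Chebyshev's inequality, $\Pr[|X\cap B|<2\kappa]\le4/\nu$. So $e$ fails with probability at most $8b^3/(C\gamma\kappa)$. This proves~(i).

For (ii), fix $R\in\Rc$, and call an edge $e\in R$ \emph{good} if $\mu_e(R)>2M\varepsilon=1/(8M^2)$. The expected number of arcs spanned by $R$ is
\[
\sum_{e\in R}\rho_e\,\mu_e(R)\ge1/M.
\]
Since $\rho(R)\le4M$, the edges that are not good contribute at most $1/(2M)$ to this sum. Hence the good edges have $\rho$-weight at least $1/(2M^2)$, and $y$-weight at least $\kappa/(2M^3)$.

Let $e$ be good. Each initial segment in the description of $R$ splits at most one group of its order. That group is not a singleton, so its weight is at most $\varepsilon$. A cell that lies in none of these split groups is contained in $R$ or disjoint from $R$. Therefore the cells contained in $R$ have total weight at least $\mu_e(R)-M\varepsilon>\varepsilon$, and one of them is heavy. If $|R\cap X|<2\kappa$, it follows that every good edge fails, and so $z(R)\ge2\kappa$.
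\end{proof}

\begin{lemma}\label{lem:progress}
For every $\beta\ge1$ there is a positive integer $C\le(2\beta)^{O(1)}$ for which the following holds. Let $\C$ be a $\beta$-near-minimum family with positive integer demands $d(S)$, and let $y\in[0,1/C]^E$ satisfy $y(\del(S))\ge d(S)$ for all $S\in\C$. Then we can assign a vector $y'\in[0,1]^E$ to each outcome $X$ of the $C$-sample of $y$ so that $\Ex[c(y')]\le\frac34c(y)$, and every $S\in\C$ satisfies $|\del_X(S)|\ge d(S)$ or $y'(\del(S))\ge d(S)$.
\end{lemma}
\begin{proof}
Put $t=\lfloor6\beta\rfloor+1$ and $r=160t^2$. Let $L$ be as above, let $M=4L+4L^2$, take $K$ from Lemma~\ref{lem:repair}, and put $C=16K$. Let $\pi$ be the random order of Proposition~\ref{pro:order}. By Markov's inequality, each $S\in\C$ has $\cross_\pi(S)<t$ with probability at least $1/2$.

Fix an outcome $\pi$, a layout for it, and $\kappa\in\{1,2,4,\dots\}$. Let $\Rc$ consist of the sets $\del(S)$ with
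\[
S\in\C,\qquad \cross_\pi(S)<t,\qquad \kappa\le d(S)<2\kappa,\qquad y(\del(S))<2d(S).
\]
Let $P$ contain each edge $e$ independently with probability $10t^2y_e/\kappa\le1$. For $R\in\Rc$, the mean of $|P\cap R|$ lies between $10t^2$ and $40t^2$. By the inequalities of Chebyshev and Markov, each of the events $|P\cap R|<5t^2$ and $|P\cap R|>r$ has probability at most $1/4$. So $R$ spans an arc of the digraph of Lemma~\ref{lem:digraph} with probability at least $1/2$. Lemma~\ref{lem:repair} now gives a vector $z^{\pi,\kappa}$ for each outcome $X$.

Define
\[
z=2\,\Ex_\pi\bigl[\max_\kappa z^{\pi,\kappa}\bigr],\qquad y'=y/2+z,
\]
where the maximum is taken in each coordinate. Then $y'\le(\frac12+2K)y\le1$. Also $\Ex_X[z]\le2\sum_\kappa Ky/(C\kappa)\le y/4$, which gives the bound on the cost.

Suppose that $|\del_X(S)|<d(S)$. If $y(\del(S))\ge2d(S)$, then $y/2$ already meets the demand. Otherwise, take $\kappa$ with $\kappa\le d(S)<2\kappa$. Whenever $\cross_\pi(S)<t$ we have $z^{\pi,\kappa}(\del(S))\ge2\kappa$. Hence $z(\del(S))\ge2\kappa>d(S)$.
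\end{proof}

\subsection*{Description of the rounding algorithm:}
Let $y^0$ be the input vector, and let $C$ be as in Lemma~\ref{lem:progress}. For $F\subseteq E$, define
\[
\lp(F)=\min\bigl\{c(y):\ y\in[0,1]^{E\setminus F},\ \ y(\del(S)\setminus F)\ge\lfloor y^0(\del(S))\rfloor-|\del_F(S)|\ \ \forall S\in\C\bigr\},
\]
and let $\Phi(F)=c(F)+5C\cdot\lp(F)$. Start with $F=\emptyset$. While some right-hand side is positive, compute an optimal solution $y$ of this LP and do the following.
\begin{enumerate}[(a)]
\item If some edge $e\notin F$ has $c_e=0$ or $y_e\ge1/C$, add $e$ to $F$.
\item Otherwise, add to $F$ the outcome $X$ of the $C$-sample of $y$ that minimizes $\Phi(F\cup X)$.
\end{enumerate}
The orders, layouts and digraphs above are used only in the analysis.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
In step (a), the restriction of $y$ stays feasible because $y_e\le1$. So $\Phi$ changes by at most $c_e-5Cc_ey_e\le0$.

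In step (b) we have $c(y)>0$. Apply Lemma~\ref{lem:progress} to the graph $(V,E\setminus F)$ and the cuts with positive right-hand side. Since $y'\le1$, the restriction of $y'$ to $E\setminus(F\cup X)$ is feasible for the LP of $F\cup X$. Therefore
\[
\Ex[\Phi(F\cup X)]\le c(F)+C\,c(y)+\tfrac{15}{4}C\,c(y)<\Phi(F).
\]
The chosen outcome thus strictly decreases $\Phi$, and in particular it is nonempty.

The algorithm stops after at most $|E|$ steps with all demands met, and its output satisfies $c(F)\le\Phi(\emptyset)\le5C\,c(y^0)$. We take $\alpha(\beta)=5C$.
\end{proof}

\noindent\textbf{Remark}:
The factor $\alpha(\beta)$ must grow at least linearly. Let $G$ be a star with $m$ edges of unit cost and unit capacity, let $\beta$ be an integer, and let $\C$ consist of all sets of $\beta$ leaves. The vector $y\equiv1/\beta$ has cost $m/\beta$, while $F$ needs at least $m-\beta+1$ edges.

\section{An $O(1)$-Approximation Algorithm for $\pqfgc$}\label{sec:fgc}

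In this section we prove Theorem~\ref{thm:fgc}. We need two more standard tools.

\begin{proposition}[\cite{NNI97}]\label{pro:enum}
For fixed $\beta$, all $\beta$-approximate minimum cuts of a capacitated graph with positive minimum cut capacity can be listed in deterministic polynomial time.
\end{proposition}

\begin{proposition}[Round-or-cut; see \cite{CFLP00}]\label{pro:roc}
Consider an LP relaxation over $[0,1]^E$ whose inequalities have polynomial encoding length. Suppose that a polynomial-time procedure, given $x\in[0,1]^E$, returns either an inequality of the relaxation violated by $x$ or a feasible edge-set of cost at most $\alpha\,c(x)$. Then the integrality gap is at most $\alpha$, and there is an $\alpha$-approximation algorithm.
\end{proposition}
\begin{proof}
The first claim is immediate. For the second, scale the costs to integers. For an integer $\tau$, run the ellipsoid method on the relaxation with the extra constraint $c(x)\le\tau$, using the procedure for separation. We either obtain a solution of cost at most $\alpha\tau$, or learn that the optimal value $\opt$ exceeds $\tau$. Binary search on $\tau$ gives a solution of cost at most $\alpha\cdot\opt$.
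\end{proof}

The next two lemmas adapt Theorem~\ref{thm:round} to edges with positive integer capacities $u$. Both are used again in Section~\ref{sec:cap}.

\begin{lemma}\label{lem:classes}
Given $y\in[0,1]^E$ and an explicitly listed $\beta$-near-minimum family $\C$, we can find in polynomial time a set $F\subseteq E$ with $c(F)\le\alpha(\beta)c(y)$ such that, for all $S\in\C$ and all $\theta>0$,
\[
\sum_{e\in\del(S):\,u_e\le\theta}u_ey_e\ge6\theta\qquad\text{implies}\qquad u(\del_F(S))\ge\theta.
\]
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:round} separately to each class $U_j=\{e:2^j\le u_e<2^{j+1}\}$, and let $F$ be the union of the outputs. The sum in the statement is at most
\[
\sum_{j\ge0:\,2^j\le\theta}2^{j+1}\bigl(|\del_F(S)\cap U_j|+1\bigr)\le2u(\del_F(S))+4\theta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:base}
Suppose that $u\le k$, and that $x\in[0,1]^E$ satisfies $\sum_{e\in\del(S)}u_ex_e\ge k$ for every cut $S$. Then we can find in polynomial time a set $H\subseteq E$ with $c(H)=O(c(x))$ and $u(\del_H(S))\ge0.9k$ for every cut $S$.
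\end{lemma}
\begin{proof}
Let $H_0=\{e:x_e\ge1/60\}$. For $i\ge0$, let $y^i$ equal $60\cdot2^{-i}x$ outside $H_0$ and zero on $H_0$, and put $\sigma_i(S)=\sum_{e\in\del(S)}u_ey^i_e$. We construct sets $H_0\subseteq H_1\subseteq\cdots$ such that every cut $S$ satisfies
\begin{equation}\label{eq:invariant}
u(\del_{H_i}(S))\ge0.9k\qquad\text{or}\qquad\sigma_i(S)\ge6k.
\end{equation}
For $i=0$ this follows from the hypothesis on $x$.

Given $H_i$, let $\C_i$ consist of the cuts with $u(\del_{H_i}(S))<0.9k$ and $\sigma_i(S)<12k$. Consider the capacitated graph whose cut function is $u(\del_{H_i}(S))+\sigma_i(S)/6$. By \eqref{eq:invariant} its minimum cut capacity is at least $0.9k$, and the members of $\C_i$ have capacity below $2.9k$. So $\C_i$ is $4$-near-minimum, and we can list it by Proposition~\ref{pro:enum}. Apply Lemma~\ref{lem:classes} to $y^i$ and $\C_i$, and add the output to $H_i$ to obtain $H_{i+1}$. By \eqref{eq:invariant} and the choice $\theta=k$, every member of $\C_i$ has capacity at least $k$ in $H_{i+1}$. Every other cut satisfies \eqref{eq:invariant} for $i+1$ by the definition of $\C_i$.

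For $i=\lceil\log_2|E|\rceil$ we have $\sigma_i(S)\le k|E|2^{-i}\le k$ for all $S$, so we can return $H=H_i$. Its cost is at most $60c(x)+\alpha(4)\sum_ic(y^i)\le(60+120\alpha(4))\,c(x)$.
\end{proof}

We solve a slightly more general problem than $\pqfgc$. Fix $\ell\ge2$. We are given edge-sets $E_1,\dots,E_\ell$ with union $E$, and positive integers $k_1,\dots,k_\ell$. A cut $S$ is \emph{deficient} for an edge-set $A$ if $|\del_A(S)\cap E_i|<k_i$ for all $i$, and $A$ is feasible if no cut is deficient for it. Nested sets $E_i$ give the multi-tier problem of \cite{CJK26}. We obtain $\pqfgc$ by taking $\ell=2$, letting $E_1$ be the set of safe edges and $E_2=E$, and setting $k_1=p$ and $k_2=p+q$.

The relaxation minimizes $c(x)$ over $x\in[0,1]^E$ subject to
\begin{equation}\label{eq:fgclp}
\sum_{i=1}^{\ell}\frac{x\bigl((\del(S)\cap E_i)\setminus A\bigr)}{k_i-|\del_A(S)\cap E_i|}\ge1\qquad\text{for all $A\subseteq E$ and all $S$ deficient for $A$.}
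\end{equation}
For the incidence vector of a feasible set, one of the terms is at least one, so these inequalities are valid.

\subsection*{Description of the round-or-cut procedure for $\pqfgc$:}
Let $x\in[0,1]^E$ be given. As in \cite{BCHI24,IV25,CJK26}, we use auxiliary capacities. Put $k=\prod_ik_i$ and $u_e=\sum_{i:\,e\in E_i}k/k_i$, so that $u_e\le\ell k$.
\begin{enumerate}[(1)]
\item The inequalities \eqref{eq:fgclp} for $A=\emptyset$ say that $\sum_{e\in\del(S)}u_ex_e\ge k$ for all cuts $S$. Test them by a minimum cut computation, and return a violated one if there is any.
\item Apply Lemma~\ref{lem:base} to the capacities $u'=\min(u,k)$ and the vector $x'=\min(\ell x,1)$. Let $H$ be the output.
\item Let $A=\{e:x_e\ge1/\ell\}$, and list the family $\C$ of cuts deficient for $H\cup A$. If \eqref{eq:fgclp} fails for $A$ and some $S\in\C$, return that inequality.
\item For each $i$, apply Theorem~\ref{thm:round} to $\C$ and the vector $\ell x$ on the graph $(V,E_i\setminus A)$, obtaining $F_i$. Return $H\cup A\cup F_1\cup\dots\cup F_\ell$.
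\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:fgc}]
We first check the hypothesis of Lemma~\ref{lem:base} in step (2). If $u_e\le k$ or $x'_e=\ell x_e$, then $u'_ex'_e\ge u_ex_e$. Any other edge has $u'_ex'_e=k$. So $\sum_{e\in\del(S)}u'_ex'_e\ge k$ for every cut $S$.

Under the capacities $u$, every cut of $(V,H)$ has capacity at least $0.9k$, and every member of $\C$ has capacity below $\ell k$. Hence $\C$ is $2\ell$-near-minimum, and step (3) takes polynomial time by Proposition~\ref{pro:enum}.

Suppose that we reach step (4), and let $S\in\C$. Some term of \eqref{eq:fgclp}, say the $i$th, is at least $1/\ell$. Its denominator is an integer, so $|\del_{F_i}(S)|\ge k_i-|\del_A(S)\cap E_i|$. Since $F_i\subseteq E_i\setminus A$, the cut $S$ is not deficient for $A\cup F_i$. The output is therefore feasible. Its cost is at most
\[
\bigl(O(\ell)+\ell^2\alpha(2\ell)\bigr)\,c(x)\le\ell^{O(1)}c(x).
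\]
Proposition~\ref{pro:roc} gives the result for every fixed $\ell$, and the case $\ell=2$ is the theorem.
\end{proof}

\section{An $O(1)$-Approximation Algorithm for $\capk$}\label{sec:cap}

In this section we prove Theorem~\ref{thm:cap}. For an edge-set $A$ and a cut $S$, let $D_A(S)=k-u(\del_A(S))$. We now call $S$ \emph{deficient} for $A$ if $D_A(S)>0$. The knapsack-cover relaxation \cite{CFLP00} minimizes $c(x)$ over $x\in[0,1]^E$ subject to
\begin{equation}\label{eq:kc}
\sum_{e\in\del(S)\setminus A}\min(u_e,D_A(S))\,x_e\ge D_A(S)\qquad\text{for all $A\subseteq E$ and all $S$ deficient for $A$.}
\end{equation}

Most of the work concerns the following priority covering problem. For a cut $S$ deficient for $H$, let
\[
R_H(S)=\{e\in\del(S)\setminus H:\ u_e\ge D_H(S)\}
\]
be the set of edges that would repair $S$ on their own. Define
\[
\lp^*(H)=\min\bigl\{c(y):\ y\in\mathbb{R}_{\ge0}^{E\setminus H},\ \ y(R_H(S))\ge1\text{ for all $S$ deficient for $H$}\bigr\}.
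\]
If $H\subseteq H'$ and $S$ is still deficient for $H'$, then
\begin{equation}\label{eq:monotone}
R_H(S)\cap H'=\emptyset\qquad\text{and}\qquad R_H(S)\subseteq R_{H'}(S).
\end{equation}

\begin{lemma}\label{lem:priority}
Suppose that $u(\del_H(S))\ge0.9k$ for every cut $S$, and that $\lp^*(H)$ is finite. Then we can extend $H$ in polynomial time to a feasible solution of $\capk$, at an additional cost of $O(\lp^*(H))$.
\end{lemma}

We prove this by applying Lemma~\ref{lem:repair} to the sets $R_H(S)$. Lemma~\ref{lem:digraph} does not supply the digraphs, because a cut may contain any number of edges of small capacity. The next three lemmas construct them in a different way.

Fix $H$ and a feasible solution $y$ of the LP above, and drop the subscript $H$. For a deficient cut $S$, let
\[
R^+(S)=\{e\in\del(S)\setminus H:\ u_e\ge D(S)/2\}\supseteq R(S).
\]
A deficient cut $S$ is \emph{critical} if $y(R^+(S))\le11/10$.

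Also fix a cyclic order $\pi$ and a layout for it. A cut $S$ with $\cross_\pi(S)=2$ is an \emph{interval cut}. Mark a point, called a \emph{site}, just after the subinterval of each vertex. Up to complementation, the interval cuts correspond to the pairs of distinct sites. We say that a cut $T$ \emph{separates} two edges if one has both end-vertices in $T$ and the other has both end-vertices outside $T$.

\begin{lemma}\label{lem:window}
We can choose, for each critical interval cut $S$, a set $W(S)\subseteq R(S)$ with $y(W(S))\ge1/10$ so that the following holds. If $S$ and $T$ are critical interval cuts and some $f\in W(T)$ has $u_f<D(S)/2$, then $T$ separates no two edges of $W(S)$.
\end{lemma}
\begin{proof}
Bend the layout into a circle. Draw each edge as the straight chord between its ends, and each interval cut as the straight chord between its sites. Perturb the ends, keeping their order, so that no edge passes through a crossing point of two cut chords.

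Fix a critical interval cut $S$ with sites $a,b$. For two points $v,v'$ of the disk that lie on no edge, let $h(v,v')$ be the total capacity of the edges of $H$ that cross the segment $vv'$. Let $m(v,v')$ be the total $y$-weight of the edges of $E\setminus H$ that cross this segment and have capacity at least $D(S)/2$. Both functions are additive along a segment and satisfy the triangle inequality. We have $m(a,b)\le11/10$. Since $y$ is feasible, any two distinct sites $v,v'$ satisfy
\begin{equation}\label{eq:corner}
h(v,v')\le k-D(S)/2\quad\Longrightarrow\quad m(v,v')\ge1.
\end{equation}

Call a deficient interval cut with sites $a',b'$ \emph{weak} for $S$ if $m(a',b')\le2/5$. Suppose that the chord of a weak cut crosses $ab$ at an interior point $o$. We claim that
\begin{equation}\label{eq:near}
h(a,o)\le h(o,b)\quad\Longrightarrow\quad m(a,o)\ge4/5,
\end{equation}
and likewise with $a$ and $b$ exchanged. Assume the left side of \eqref{eq:near}, and name $a',b'$ so that $h(a',o)\le h(o,b')$. We have $h(a,b)+h(a',b')\le2k-D(S)$. The triangle inequality through $o$ gives
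\[
h(a,a')\le k-D(S)/2\qquad\text{and}\qquad h(a,b')+h(b,a')\le2k-D(S).
\]
By \eqref{eq:corner}, we have $m(a,a')\ge1$, and also $m(a,b')\ge1$ or $m(b,a')\ge1$. The last alternative is impossible, because
\[
m(a,a')+m(b,a')\le m(a,b)+2m(o,a')\le\tfrac{11}{10}+\tfrac45<2.
\]
Hence $2\le m(a,a')+m(a,b')\le2m(a,o)+\frac25$, which proves \eqref{eq:near}.

So every such crossing point $o$ has $m(a,o)\ge4/5$ or $m(o,b)\ge4/5$. It cannot have both, since $m(a,b)<8/5$. We claim that the same alternative holds for all of them. Suppose instead that $m(a,o)\ge4/5$ and $m(o',b)\ge4/5$ for two such points $o,o'$. Then $o'$ lies between $a$ and $o$. By \eqref{eq:near} and its mirror image, $h(a,o')>h(a,b)/2>h(a,o)$, which is impossible.

We may thus assume that $m(a,o)\ge4/5$ for all these crossing points. Let $W_1(S)$ consist of the edges of $R^+(S)$ that cross $ab$ between $a$ and the crossing point nearest to $a$. If there is no crossing point, let $W_1(S)=R^+(S)$. Then $y(W_1(S))\ge4/5$. If an interval cut separates two edges that cross $ab$, then its chord crosses $ab$ between them. Hence no cut that is weak for $S$ separates two edges of $W_1(S)$.

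Next, let $W_2(S)$ consist of the edges $f\in\del(S)\setminus H$ with
\[
y(\{g\in\del(S)\setminus H:\ u_g>u_f\})\le2/5.
\]
Since $y(R(S))\ge1$, we have $W_2(S)\subseteq R(S)$ and $y(W_2(S))\ge2/5$. Put $W(S)=W_1(S)\cap W_2(S)$. Both sets lie in $R^+(S)$, so $y(W(S))\ge\frac45+\frac25-\frac{11}{10}=\frac1{10}$. Finally, if $f\in W(T)\subseteq W_2(T)$ and $u_f<D(S)/2$, then $T$ is weak for $S$. The lemma follows.
\end{proof}

We return to the line, and identify each edge with the interval between its ends.

\begin{definition}[Witness]
A \emph{witness} for an edge-set $P$ is a tuple $(a,b,\theta,e,f)$ with the following properties. The points $a<b$ are not ends of edges. Among the edges of $P$ of capacity at least $\theta$, the two edges $e$ and $f$ are precisely those that contain exactly one of $a,b$. Both of them contain $a$, and $e$ precedes $f$ in the order by nonincreasing capacity. We call $(e,f)$ the \emph{pair} of the witness.
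\end{definition}

\begin{lemma}\label{lem:count}
Consider a family of witnesses for $P$ in which no two members $(a,b,\theta,e,f)$ and $(a',b',\theta',e',f')$ satisfy
\begin{equation}\label{eq:forbidden}
u_f<\theta'\qquad\text{and}\qquad e'\subseteq[a,b]\subseteq f'.
\end{equation}
Then the family has at most $12|P|$ distinct pairs.
\end{lemma}
\begin{proof}
Assume that $P\neq\emptyset$, and insert its edges one at a time in the order by nonincreasing capacity. At any moment, for a point $v$ that is not an end, let $\cov(v)$ be the set of inserted edges that contain $v$. Points with the same set form a \emph{class}. An insertion splits some of the classes in two. There are at most $2|P|+1$ classes at the end. So there are at most $2|P|$ splits in total, and at most $4|P|+1$ point sets ever occur as classes.

Choose one witness $(a,b,\theta,e,f)$ for each pair. Let $A$ and $B$ be the classes of $a$ and $b$ just before $f$ is inserted. All edges inserted so far have capacity at least $\theta$, so at that moment
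\begin{equation}\label{eq:parent}
\cov(A)=\cov(B)\,\dot\cup\,\{e\},\quad\text{and $e$ has the leftmost right end in $\cov(A)$.}
\end{equation}
In particular, $A$ and $f$ determine $e$. We count the pairs in three cases.

\smallskip
\emph{Case 1: $f$ splits $A$.} Each split accounts for at most one pair, so there are at most $2|P|$ such pairs.

\smallskip
\emph{Case 2: $f$ splits neither $A$ nor $B$.} Then $A\subseteq f$ and $B\cap f=\emptyset$. We claim that there is no witness $(a^*,b^*,\theta^*,e^*,f^*)$, with $f^*$ later than $f$, for which the class of $a^*$ just before the insertion of $f^*$ is the same set $A$. Suppose that there is one.

If $e^*$ was inserted before $f$, then $e^*=e$ by \eqref{eq:parent}. So $b^*$ and $b$ lie in the same edges inserted before $f$, that is, $b^*\in B$. But $f\ne e^*$ contains $a^*$, and hence it contains $b^*$. This contradicts $B\cap f=\emptyset$.

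If $e^*$ was not inserted before $f$, then $b^*$ and $a^*$ lie in the same edges inserted before $f$, so $b^*\in A$. This is also a contradiction, because $b^*$ is not in the class of $a^*$ just before the insertion of $f^*$.

The claim shows that each set $A$ accounts for at most one pair in Case~2. So there are at most $4|P|+1$ such pairs.

\smallskip
\emph{Case 3: $f$ splits $B$.} Fix the split, that is, fix $B$ and $f$. Let $(a_i,b_i,\theta_i,e_i,f)$, for $i=1,\dots,j$, be the chosen witnesses that belong to it, numbered so that $a_1<\dots<a_j$. The edges $e_i$ are distinct, so by \eqref{eq:parent} each $e_i$ contains only $a_i$ among these points. All the $a_i$ lie in $f$, and all the $b_i$ lie to the right of $f$. Thus, for $1<i<j$,
\[
e_i\subseteq[a_1,a_j]\subseteq f\cap[a_1,b_1].
\]
We claim that, for such an $i$, the edge $f$ is the earliest edge $f'$ such that $(e_i,f')$ is a pair of the family and $e_i\subseteq f'$.

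Suppose that an earlier $f'\supseteq e_i$ has a witness $(a',b',\theta',e_i,f')$ in the family. Since $f'$ contains $a_i$, we have $f'\in\cov(B)$ by \eqref{eq:parent}, and so $[a_1,b_1]\subseteq f'$. The point $b'$ lies to the right of $f'$, hence to the right of $b_1$ and of $f$. On the other hand, $a'\in e_i\subseteq f$. So $f$ contains exactly one of $a',b'$, and it differs from $e_i$ and $f'$. This forces $u_f<\theta'$. Now the witnesses of $(e_1,f)$ and $(e_i,f')$ satisfy \eqref{eq:forbidden}, a contradiction.

By the claim, each edge of $P$ occurs at most once, over all splits, as an $e_i$ with $1<i<j$. Each split has at most two further pairs. So Case~3 has at most $5|P|$ pairs.

\smallskip
The total is at most $11|P|+1\le12|P|$.
\end{proof}

\begin{lemma}\label{lem:digraph2}
Suppose that $y\le1/40$, and let $P$ contain each edge $e\in E\setminus H$ independently with probability $y_e$. There are digraphs $\Gamma_P$ on $P$ of out-degree at most $48$ such that, for each critical interval cut $S$, the set $R(S)$ spans an arc with probability at least $1/20000$.
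\end{lemma}
\begin{proof}
Let $S$ be a critical interval cut with sites $a<b$. Divide $W(S)$ into its \emph{left part}, the edges that contain $a$, and its \emph{right part}, the edges that contain $b$. Join two edges $e,f\in P$ if, for some such $S$, we have $P\cap R^+(S)=\{e,f\}$ and both lie in the same part of $W(S)$.

A pair that comes from a left part has the witness $(a,b,D(S)/2,e,f)$, after naming $e$ and $f$ in the right order. By Lemma~\ref{lem:window}, no two of these witnesses satisfy \eqref{eq:forbidden}. A witness for $P$ is also a witness for every $Q\subseteq P$ that contains its pair. So, by Lemma~\ref{lem:count} and its mirror image for right parts, every $Q\subseteq P$ contains at most $24|Q|$ joined pairs. Repeatedly remove a node of degree at most $48$, directing its remaining pairs away from it. This defines $\Gamma_P$.

One part of $W(S)$ has $y$-weight at least $1/20$. We have $1-y_e\ge\exp(-2y_e)$ for all $e$, and $y(R^+(S))\le11/10$. So $P\cap R^+(S)$ consists of exactly two edges, both from this part, with probability at least
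\[
\frac12\cdot\frac1{20}\cdot\Bigl(\frac1{20}-\frac1{40}\Bigr)\cdot\exp(-2.2)>\frac1{20000}.\qedhere
\]
\end{proof}

\subsection*{Description of the algorithm for the priority covering problem:}
Take $K$ from Lemma~\ref{lem:repair} with $M=20000$. Put $C=126K$ and $C'=C+240\alpha(2)$, and let
\[
\Psi(H)=c(H)+43C'\cdot\lp^*(H).
\]
While $H$ has deficient cuts, list them, compute an optimal solution $y$ for $\lp^*(H)$, and do the following.
\begin{enumerate}[(a)]
\item If some edge $e\notin H$ has $c_e=0$ or $y_e\ge1/C$, add $e$ to $H$.
\item Otherwise, apply Lemma~\ref{lem:classes} to the deficient cuts and the vector $240y$ on $(V,E\setminus H)$, obtaining $F$. Add $F\cup X$ to $H$, where $X$ is the outcome of the $C$-sample of $y$ that minimizes $\Psi(H\cup F\cup X)$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:priority}]
At all times, the deficient cuts are $\frac{10}9$-approximate minimum cuts of $(V,H)$ with capacities $u$. So each step takes polynomial time, by Proposition~\ref{pro:enum}. By \eqref{eq:monotone}, step (a) lowers the LP value by at least $c_ey_e$, and hence it does not increase $\Psi$.

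Consider step (b), where $c(y)>0$. Let $\pi$ be the random order of Proposition~\ref{pro:order} for the deficient cuts. For each such cut $S$, the number $\cross_\pi(S)$ is even, at least $2$, and has mean at most $10/3$. So $S$ is an interval cut with probability at least $1/3$.

For a fixed $\pi$, the sets $R(S)$ of the critical interval cuts are $5$-simple subsets of $E\setminus H$, and each has $y$-weight at most $11/10$. By Lemma~\ref{lem:digraph2}, we can apply Lemma~\ref{lem:repair} to them with $\kappa=1$. This gives a vector $z^\pi$ for each outcome $X$. Put
\[
y'=\tfrac{20}{21}\,y+3\,\Ex_\pi[z^\pi].
\]
Then $\Ex_X[c(y')]\le(\frac{20}{21}+\frac{3K}{C})\,c(y)=\frac{41}{42}\,c(y)$.

Let $S$ be deficient for $H'=H\cup F\cup X$. We claim that $y'(R(S))\ge1$, where $R$, $R^+$ and $D$ still refer to $H$. The edges of $R^+(S)\setminus R(S)$ have capacities between $D(S)/2$ and $D(S)$. If their $y$-weight were at least $1/20$, then Lemma~\ref{lem:classes} with $\theta=D(S)$ would give $u(\del_F(S))\ge D(S)$, and $S$ would not be deficient for $H'$. So their weight is below $1/20$. If $S$ is not critical, it follows that $y(R(S))>21/20$, and the claim holds. If $S$ is critical, we use that $R(S)\cap X=\emptyset$ by \eqref{eq:monotone}. Then $z^\pi(R(S))\ge2$ whenever $S$ is an interval cut for $\pi$, and again the claim holds.

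By the claim and \eqref{eq:monotone}, we have $\lp^*(H')\le c(y')$. Also $\Ex[c(F\cup X)]\le C'c(y)$. Therefore
\[
\Ex[\Psi(H')]-\Psi(H)\le C'c(y)-\tfrac{43}{42}C'c(y)<0.
\]
So step (b) strictly decreases $\Psi$, and in particular it adds an edge. After at most $|E|$ steps no cut is deficient. The final cost is at most the initial value of $\Psi$, which proves the lemma.
\end{proof}

\subsection*{Description of the round-or-cut procedure for $\capk$:}
Let $x\in[0,1]^E$ be given.
\begin{enumerate}[(1)]
\item Test the inequalities \eqref{eq:kc} for $A=\emptyset$ by a minimum cut computation, and return a violated one if there is any.
\item Apply Lemma~\ref{lem:base} to $x$, and let $A$ be the union of its output and $\{e:x_e\ge1/7\}$. List the family $\C$ of cuts deficient for $A$. If \eqref{eq:kc} fails for $A$ and some $S\in\C$, return that inequality.
\item Apply Lemma~\ref{lem:classes} to $\C$ and the vector $y=7x$ on $(V,E\setminus A)$, obtaining $F$.
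\item Extend $H=A\cup F$ by Lemma~\ref{lem:priority}, and return the result.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Every cut of $(V,A)$ has capacity at least $0.9k$. So $\C$ is $2$-near-minimum and can be listed in polynomial time. By Lemmas~\ref{lem:classes} and~\ref{lem:base}, we have $c(H)=O(c(x))$.

Let $S$ be deficient for $H$, and put $\theta=D_A(S)$. Then $S\in\C$ and $u(\del_F(S))<\theta$. By Lemma~\ref{lem:classes},
\[
\sum_{e\in\del(S)\setminus A:\ u_e\le\theta}u_ey_e<6\theta.
\]
On the other hand, \eqref{eq:kc} gives $\sum_{e\in\del(S)\setminus A}\min(u_e,\theta)\,y_e\ge7\theta$. So the edges of $\del(S)\setminus A$ with capacity above $\theta$ have $y$-weight at least one. By \eqref{eq:monotone}, all of them belong to $R_H(S)$.

Hence $\lp^*(H)\le7c(x)$, and step (4) returns a feasible solution of cost $O(c(x))$. Proposition~\ref{pro:roc} completes the proof.
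\end{proof}

\end{document}
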